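# Exponential estimates for the radiation from slow vortex collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that slow collisions of vortices in the critically coupled abelian Higgs model are elastic up to an exponentially small error. If two vortices come in without radiation at a speed of order $\epsilon$, then they separate again, and the energy transferred to radiation and to internal vibrations is $O(\mathrm e^{-c/\epsilon})$. The bound is uniform in the initial distance and persists for an exponentially long time after the collision. The same bound holds after the collision of any number of vortices, provided that they separate. The proof constructs an almost invariant slow manifold for a system in which the whole field is slow and the failure of the Bogomolny equations is fast.

**Contents.** 1. Introduction. 2. Exponential estimates for vortex collisions. 3. Proof of main result. 4. The scattering of two vortices.

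## 1. Introduction

Many field theories have families of static solitons which all have the same energy. Examples are vortices, monopoles and sigma model lumps [5, 11]. Manton [9] proposed that slow solitons follow geodesics on the moduli space of these static solutions. The reduction neglects radiation, so one needs to know how much radiation a collision produces.

For monopoles the photon is massless, and formal calculations give a power of the speed [10]. For vortices all fields are massive. It has therefore long been expected that the loss is exponentially small in the inverse speed; see [10, 11, 17] for the heuristic picture. In this paper we prove such an estimate.

### 1.1. Slow vortices

Stuart [18] justified the geodesic approximation for two vortices of speed $\epsilon$ on time intervals of length $O(\epsilon^{-1})$, and Palvelev [15] treated any number of vortices. Their remainders are bounded by a fixed power of $\epsilon$. Gustafson and Sigal [4] derived effective equations for widely separated vortices. Recently Lührmann, Palacios, Pusateri, Schlag and Shahshahani [7] proved asymptotic stability of a single vortex under equivariant perturbations. These results do not bound the loss in a collision beyond a finite order in $\epsilon$.

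The closest result that goes beyond all orders concerns a scalar equation on the line. Moutinho [13] showed that a collision of two $\phi^6$ kinks is elastic up to $O(\epsilon^k)$ for every $k$. As far as we know, no bound of this kind has been proved for vortices.

### 1.2. Slow manifolds

Our method comes from Kristiansen and Wulff [6], who build on MacKay [8] and Neishtadt [14]. For an analytic slow-fast system they improve an approximately invariant graph repeatedly, by solving for the fast variables. After $O(\epsilon^{-1})$ steps, Cauchy estimates give an error field of size $\mathrm e^{-c/\epsilon}$. Only the inverse of the fast operator enters. That operator may therefore be unbounded, and no non-resonance condition is needed. If the fast energy is positive, a Lyapunov function keeps solutions exponentially close to the graph for times of order $\epsilon^{-2}$ [6, Corollary 2.2].

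This time scale suits collisions. In a time $\epsilon^{-2}$ vortices separate by a distance $\epsilon^{-1}$, and then their interaction is itself exponentially small.

### 1.3. A slow manifold for vortices

Three difficulties have to be overcome.

First, the moduli space is a non-compact quotient by the gauge group. We do not parametrize it. We regard the whole field as slow and adjoin the left-hand sides of the Bogomolny equations as fast variables. The use of such quantities as unknowns is familiar from wave maps [16]; see also [20] for the gradient flow of the present model.

Second, the distance to the slow manifold must be identified with radiation. For this we show that the slow manifold depends almost locally on the field. We then use a Dirac equation known from the supersymmetric version of the model [3].

Third, the growth rate $O(\epsilon)$ in the stability estimate of [6] is too large on the incoming side, where it competes with the decay of the interaction. We correct the Lyapunov function by two terms. One is a localized momentum, as in [2, 12]. The other removes the leading feedback of the fast variables on the slow ones.

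The results are stated in Section 2, and the main theorem is proved in Section 3. In Section 4 we use a virial identity to show that two vortices do separate.

## 2. Exponential estimates for vortex collisions

We fix notation in Section 2.1 and describe the model and our measure of radiation in Section 2.2. Section 2.3 contains the results. In Section 2.4 we construct solutions to which they apply.

### 2.1. Some notation

We identify $\mathbb R^2$ with $\mathbb C$. For a Higgs field $\phi:\mathbb R^2\to\mathbb C$ and a real potential $A=(A_1,A_2)$ put
$$D_j=\partial_j-\mathrm iA_j,\quad \Delta_A=D_1^2+D_2^2,\quad B=\partial_1A_2-\partial_2A_1,\quad m=\tfrac12(1-|\phi|^2).$$
Let $\partial_\pm=\partial_1\pm\mathrm i\partial_2$, $D_\pm=D_1\pm\mathrm iD_2$ and $a=-\mathrm i(A_1+\mathrm iA_2)$. Then
$$D_+=\partial_++a,\qquad D_-=\partial_--\bar a,\qquad B=\operatorname{Re}\partial_-a .$$

For $f=(f_1,f_2):\mathbb R^2\to\mathbb C^2$ we regard $f_1$ as charged and $f_2$ as neutral. Thus we set
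$$\nabla^Af=(Df_1,\nabla f_2),\qquad \|f\|_k^2=\sum_{i\le k}\|(\nabla^A)^if\|_{L^2}^2,\qquad Jf=(f_1,\bar f_2).$$
The same norms are used for single components and for pairs of such fields, and $\|\cdot\|_{-1}$ is dual to $\|\cdot\|_1$. The Hermitian $L^2$ product $(\cdot,\cdot)$ is linear in its first argument, and $\langle\cdot,\cdot\rangle$ is its real part. Since $|\nabla|f||\le|\nabla^Af|$, we have, uniformly in $A$,
$$\|f\|_{L^4}^2\le C\|f\|_0\|\nabla^Af\|_0,\qquad \|f\|_{L^\infty}\le C\|f\|_2. \tag{2.1}$$

We fix a smooth radial cutoff $0\le\chi\le1$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. To a velocity $v\in\mathbb C$, $|v|<1$, we associate $\lambda=\lambda(v)$, $|\lambda|<1$, and the Lorentz factor $\Gamma$ by
$$v=\frac{2\lambda}{1+|\lambda|^2},\qquad \Gamma(v)=\frac1{\sqrt{1-|v|^2}}=\frac{1+|\lambda|^2}{1-|\lambda|^2}. \tag{2.2}$$

### 2.2. Setting and assumptions

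In the temporal gauge the critically coupled abelian Higgs equations are
$$\phi_{tt}=\Delta_A\phi+m\phi,\quad A_{tt}=(-\partial_2B,\partial_1B)+\operatorname{Im}(\bar\phi D\phi),\quad \operatorname{div}A_t=\operatorname{Im}(\bar\phi\phi_t). \tag{2.3}$$
The last equation is Gauss's law. We write $q=(\phi,a)$ and $p=q_t=(u,\alpha)$.

Let $q_*$ be the radially symmetric static vortex of degree $N$ [5]. A *state* is a pair $(q,p)$ which satisfies Gauss's law and has $q-q_*,\,p\in H^k$ for all $k$. Every state generates a global smooth solution in this class [1].

The densities of energy, momentum and topological charge are
$$\mathfrak e=\tfrac12(|p|^2+|D\phi|^2+B^2+m^2),\quad \mathfrak p=-\operatorname{Re}(\bar uD\phi)-B\alpha,\quad \mathfrak n=\tfrac12\operatorname{curl}\big(A+\operatorname{Im}(\bar\phi D\phi)\big).$$
Their integrals $E$, $P$ and $\pi N$ are conserved. Define
$$b=(\psi,\beta)=(D_+\phi,B-m),\qquad \tau=(\eta,\gamma)=(D_-\phi,B+m),$$
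$$\Psi=(p,b),\qquad \Phi=(\tau,Jp).$$
The Bogomolny equations for static vortices are $b=0$. Expanding gives
$$|\Phi|^2+|\Psi|^2=4\mathfrak e,\qquad |\Phi|^2-|\Psi|^2=4\mathfrak n,\qquad \Psi\cdot\bar\Phi=-2\mathfrak p. \tag{2.4}$$
For constant $\lambda=\lambda(v)$ it follows that
$$\|\Psi+\lambda\Phi\|_0^2=2(1-|\lambda|^2)\big(\Gamma(v)(E-v\cdot P)-\pi N\big). \tag{2.5}$$
The last bracket is the energy in the frame moving with velocity $v$, less the rest mass of the vortices.

This suggests the following gauge invariant measure of radiation. Given points $x_1,\dots,x_N$ at mutual distances at least $d$, and velocities $v_1,\dots,v_N$, put
$$\lambda(x)=\sum_j\lambda(v_j)\,\chi\Big(\frac{8(x-x_j)}d\Big),\qquad Y=(Y^p,Y^b)=\Psi+\lambda\Phi,\qquad \mathfrak d=\|Y\|_2. \tag{2.6}$$
We call $\mathfrak d$ the *defect*. It detects both free radiation and internal vibrations of the vortices. We write $\Omega_j=\{|x-x_j|\le d/8\}$.

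The fast variable will be $z=(b,b_t)$, with norm $\|z\|=\|b\|_2+\|b_t\|_1$. We call a state *slow* if
$$E\le\pi N+\epsilon^2\quad\text{and}\quad\|z\|\le\epsilon .$$

Fix $N\ge2$ and $\theta\in(0,1]$. We assume the following.

- **(H0)** $(q,p)$ is a solution of (2.3) in the above class, with $E\le\pi N+\epsilon^2$.
- **(H1)** The incoming lines $x_j^-(t)=y_j+v_j^-t$ satisfy $|y_j|\le1/\theta$, $|v_j^-|\le\epsilon$ and $|v_j^--v_k^-|\ge2\theta\epsilon$ for $j\ne k$.
- **(H2)** At some time $t_0\le-\epsilon^{-2}$ the state is slow, and $|\phi(t_0,x_j^-(t_0))|\le\frac12$ for all $j$. The defect with respect to $x_j^-(t_0)$, $v_j^-$ and $d=\theta\epsilon|t_0|$ is at most $\mathrm e^{-\theta d}$.

Assumption (H2) says that there is no incoming radiation beyond the size of the tails of the vortices. The time $t_0$ may be arbitrarily early.

### 2.3. Main result

**Theorem 2.1.** *There are positive constants $\epsilon_0,\delta,d_0,c,C$, depending only on $N$ and $\theta$, with the following property. Assume (H0)–(H2) with $\epsilon<\epsilon_0$, and let*
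$$-\epsilon^{-2}\le t\le T:=\delta\epsilon^{-2}.$$
*Let $x_1,\dots,x_N$ be zeros of $\phi(t)$ at mutual distances at least $d\ge d_0$, and put*
$$\mu=C(\mathrm e^{-c/\epsilon}+\mathrm e^{-cd}).$$
*Then there are velocities $|v_j|\le C\epsilon$ such that:*

*(i) The defect satisfies $\mathfrak d\le\mu$.*

*(ii) Up to errors of at most $\mu$, the disc $\Omega_j$ carries energy $\pi\Gamma(v_j)$ and momentum $\pi\Gamma(v_j)v_j$. The energy outside these discs is at most $\mu$.*

*(iii) The vortices retain their total energy and momentum:*
$$\Big|\sum_j\big(\Gamma(v_j)-\Gamma(v_j^-)\big)\Big|+\Big|\sum_j\big(\Gamma(v_j)v_j-\Gamma(v_j^-)v_j^-\big)\Big|\le\mu .$$

If the vortices leave with relative speeds of order $\epsilon$, then at time $T$ we can take $d$ of order $1/\epsilon$, and $\mu$ is exponentially small. For two vortices in their centre of mass frame, we prove that this always happens.

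**Theorem 2.2.** *Assume in addition that $N=2$ and $v_2^-=-v_1^-$. There are $c,\theta'>0$, depending only on $\theta$, such that for small $\epsilon$ the following holds. There are outgoing lines $x_j^+(t)$ whose velocities satisfy*
$$|v_1^++v_2^+|+\big||v_1^+|-|v_1^-|\big|\le\mathrm e^{-c/\epsilon}.$$
*For $T\le t\le\mathrm e^{c/\epsilon}$ the points $x_j^+(t)$ are at distance at least $d=\theta'\epsilon t$. Statements (i)–(iii) hold for these points and the velocities $v_j^+$, with $\mu=\mathrm e^{-c/\epsilon}$.*

### 2.4. Example

Take lines as in (H1) with $\pi\sum|v_j^-|^2\le\epsilon^2$, any $t_0\le-\epsilon^{-2}$, and $d=\theta\epsilon|t_0|$. Boost a unit vortex to the velocity $v_j^-$ and centre it at $x_j=x_j^-(t_0)$. It has $E=\pi\Gamma$ and $P=\pi\Gamma v_j^-$, so $\Psi+\lambda(v_j^-)\Phi=0$ by (2.5). In particular $p=-\lambda\tau$ and $b=-\lambda Jp$, which gives $\|z\|=O(\epsilon^2)$.

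Away from $x_j$ use the gauge in which $\phi>0$. In this gauge $1-\phi$, $A$, $u$ and $A_t$ decay exponentially, with all their derivatives [5]. Multiply $1-\phi$, $A$, $\operatorname{Re}u$ and $A_t$ by $\chi(8(x-x_j)/d)$, and define $\operatorname{Im}u$ by Gauss's law. The resulting field is a vacuum for $|x-x_j|\ge d/4$.

After a gauge transformation the $N$ pieces form a state of degree $N$. Its defect is $O(\mathrm e^{-cd})$ and its energy is $\pi\sum\Gamma(v_j^-)+O(\mathrm e^{-cd})$, with an absolute constant $c>0$. Hence (H0)–(H2) hold when $\theta<c$ and $\epsilon$ is small.

## 3. Proof of main result

Section 3.1 collects identities and elliptic estimates. We construct the slow manifold in Section 3.2, and compare the distance to it with the defect in Section 3.3. Sections 3.4 and 3.5 control these two quantities in time. The proof is completed in Section 3.6.

Throughout, $\epsilon$ is small. The constants $c,C>0$ may change from line to line. They depend only on $N$ and, from Section 3.4 on, on $\theta$.

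### 3.1. Preliminary lemmas

Define the complex linear operators
$$\mathcal D=\begin{pmatrix}D_+&\phi\\ \bar\phi&\partial_-\end{pmatrix},\qquad \mathcal D^*=\begin{pmatrix}-D_-&\phi\\ \bar\phi&-\partial_+\end{pmatrix},\qquad M(g)=\begin{pmatrix}g_2&g_1\\ \bar g_1&0\end{pmatrix},$$
$$L=\operatorname{diag}\big(-\Delta_A+\tfrac12(1+|\phi|^2),\ -\Delta+|\phi|^2\big),\qquad H(f,g)=(-\mathcal D^*g,\mathcal Df).$$
Put $Q(f)=M(f)f=(2f_1f_2,|f_1|^2)$. Note that $H$ is skew-adjoint and that $\mathcal D_{q+g}=\mathcal D_q+M(g)$.

The operator $\mathcal D$ is the linearized Bogomolny operator together with the usual gauge condition. We use one known fact about it: *at $q_*$, the map $\mathcal D:H^1\to L^2$ is onto, and its kernel has complex dimension $N$* [18, 19].

**Lemma 3.1.** *We have*
$$\mathcal D\mathcal D^*=L+M(b),\qquad \mathcal D^*\mathcal D=L-M(\tau),\qquad \mathcal D\tau=-J\mathcal D^*b. \tag{3.1}$$
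*Along solutions of (2.3),*
$$\Psi_t=H\Psi,\qquad \Phi_t=H\Phi,\qquad b_{tt}+Lb=Q(p)-Q(b). \tag{3.2}$$

*Proof.* To obtain (3.1), multiply out and use
$$D_\mp D_\pm=\Delta_A\pm B,\quad D_\pm(\phi f_2)=(D_\pm\phi)f_2+\phi\,\partial_\pm f_2,\quad \partial_\pm(\bar\phi f_1)=\overline{D_\mp\phi}\,f_1+\bar\phi D_\pm f_1 .$$
By the same rules, the first two equations in (2.3) read $u_t=D_-\psi-\phi\beta$ and $\alpha_t=\partial_+\beta-\bar\phi\psi$. That is, $p_t=-\mathcal D^*b$.

Gauss's law says that $\partial_-\alpha+\bar\phi u$ is real. Differentiating the definitions therefore gives
$$\psi_t=D_+u+\phi\alpha,\quad \beta_t=\partial_-\alpha+\bar\phi u,\quad \eta_t=D_-u-\phi\bar\alpha,\quad \gamma_t=\partial_+\bar\alpha-\bar\phi u .$$
Thus $b_t=\mathcal Dp$ and $\tau_t=-\mathcal D^*Jp$, while $Jp_t=\mathcal D\tau$ by (3.1). Finally, $b_{tt}=M(p)p-\mathcal D\mathcal D^*b$. ∎

**Lemma 3.2.** *There is $c_0\in(0,\frac14]$ such that, at every slow state,*
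$$\|\phi\|_{L^\infty}+\|\Phi\|_2\le C,\qquad \|\Psi\|_2\le C\epsilon, \tag{3.3}$$
$$\|f\|_k\le C(\|\mathcal Df\|_{k-1}+\|f\|_0)\quad(k=1,2), \tag{3.4}$$
$$\langle Lf,f\rangle\ge4c_0\|f\|_1^2,\qquad \|f\|_2\le C\|Lf\|_0. \tag{3.5}$$
*Estimate (3.4) also holds for $\mathcal D^*$.*

*Proof.* The energy bounds $B$, $m$ and $D\phi$ in $L^2$, and hence $1-|\phi|$ in $H^1$. So $1-|\phi|$, $m$ and $B=\beta+m$ are bounded in each $L^s$, $2\le s<\infty$.

For a charged scalar $f$ we have $\|Df\|_0^2=\|D_\pm f\|_0^2\pm\int B|f|^2$. By (2.1) this gives
$$\|f\|_1\le C(\|D_\pm f\|_0+\|f\|_0).$$
Apply this to $\eta$, which satisfies $D_+\eta=D_-\psi-2B\phi$. We get $\|D\phi\|_1\le C$. Consequently $\phi$ and $B$ are bounded, and $\|m\|_2+\|B\|_2\le C$.

Since $[D_1,D_2]=-\mathrm iB$, the displayed inequality now extends to $\|f\|_2\le C(\|D_\pm f\|_1+\|f\|_0)$. Hence $\|D\phi\|_2\le C$, and (3.4) follows. By (2.5), $\|\Psi\|_0^2\le2\epsilon^2$. Applying (3.4) to $p$ completes the proof of (3.3).

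For a neutral scalar $f$, (2.1) gives
$$\|f\|_0^2=\|\phi f\|_0^2+2\int m|f|^2\le\|\phi f\|_0^2+C\|f\|_0\|\nabla f\|_0 .$$
This proves the first inequality in (3.5). The second follows from it, from (3.1), and from (3.4) for $\mathcal D$ and $\mathcal D^*$. ∎

We call the points of $Z=\{|\tau|\ge c_0\}$ *cores*. Since $\gamma=\beta+1-|\phi|^2$, every point with $|\phi|\le\frac34$ is a core. By (3.3), $|\tau|$ is uniformly Hölder continuous. So its $L^2$ norm on the unit disc about a core is at least $c$.

A family of *separated cores* consists of $N$ cores $x_j$ at mutual distances at least $d\ge32d_1$. For such a family put
$$n_j=\chi\big((x-x_j)/d_1\big)\,\tau .$$
A *weight* is a smooth function $\omega\le1$ with $\inf\omega>0$ and $|\nabla\omega|+|\nabla^2\omega|\le\kappa\omega$. For $k\le2$, the norm $\|\omega f\|_k$ is uniformly equivalent to $\sum_{i\le k}\|\omega(\nabla^A)^if\|_0$. The constants $d_1$ and $\kappa$ are fixed in the next lemma.

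**Lemma 3.3.** *For $d_1$ large and $\kappa$ small, the following holds at every slow state and for every weight:*
$$\|\omega f\|_2\le C\|\omega Lf\|_0,\qquad \|\omega f\|_1\le C\|\omega\mathcal Df\|_0+C\|\omega f\|_{L^2(Z)}. \tag{3.6}$$
*For separated cores we also have*
$$\|\omega f\|_k\le C\|\omega\mathcal Df\|_{k-1}+C\sum_j|(\omega f,n_j)|\qquad(k=0,1,2). \tag{3.7}$$

*Proof.* Commutators with $\omega$ carry a factor $\kappa$ and can be absorbed, so it suffices to take $\omega=1$. Then (3.6) follows from (3.5) and $\mathcal D^*\mathcal D=L-M(\tau)$.

By (3.1), (3.3) and (3.5), $\mathcal D\mathcal D^*$ is uniformly coercive on $H^1$. Hence $\mathcal D$ is onto. The orthogonal projector $\Pi=\mathrm{id}-\mathcal D^*(\mathcal D\mathcal D^*)^{-1}\mathcal D$ onto its kernel satisfies
$$\|f-\Pi f\|_0\le C\|\mathcal Df\|_{-1}.$$
The operator $M(q-q_*):H^1\to L^2$ is compact, so this kernel has dimension $N$.

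The $n_j$ are orthogonal, and $c\le\|n_j\|_0\le C$. By (3.1), $\|\mathcal Dn_j\|_0\le C(d_1^{-1}+\epsilon)$. For large $d_1$ the $\Pi n_j$ are thus an almost orthogonal basis of the kernel, and
$$\|\Pi f\|_0\le C\sum_j|(f,n_j)|+C(d_1^{-1}+\epsilon)\|f\|_0 .$$
This proves (3.7) for $k=0$. The other cases follow from (3.4). ∎

The *fitted velocities* of separated cores are defined by
$$\lambda(v_j)=-(p,n_j)/(\tau,n_j). \tag{3.8}$$
They do not depend on $d$. They satisfy $|v_j|\le K_0\epsilon$ for a constant $K_0\ge1$ depending only on $N$. All velocities below are assumed to obey this bound.

For a small constant $c>0$, the following functions are weights:
$$\omega_j=\exp\Big(-cd\sum_{1\le k\le N,\ k\ne j}\chi\big(16(x-x_k)/d\big)\Big),\qquad j=0,1,\dots,N .$$
The weight $\omega_j$ equals $1$ outside the discs $\Omega_k$ with $k\ne j$. It equals $\mathrm e^{-cd}$ on the support of $n_k$ for $k\ne j$.

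**Lemma 3.4.** *Consider a slow state, separated cores and any velocities, and define $Y$ by (2.6). Then*
$$\|\omega_0\Phi\|_k+\|\omega_0\Psi\|_k\le C(\|Y\|_k+\mathrm e^{-cd})\qquad(k=0,1,2). \tag{3.9}$$
*If $\mathfrak d+\mathrm e^{-cd}$ is small, then $\phi$ has winding number one on each $\partial\Omega_j$. Moreover, statement (ii) of Theorem 2.1 holds with $\mu=C(\mathfrak d+\mathrm e^{-cd})$.*

*Proof.* Apply (3.7) to $\tau$ and use $\mathcal D\tau=-J\mathcal D^*b$. This gives
$$\|\omega_0\Phi\|_k\le C\|\omega_0\Psi\|_k+C\mathrm e^{-cd}.$$
Substituting $\Psi=Y-\lambda\Phi$ and absorbing the term with $\lambda=O(\epsilon)$ proves (3.9). By (2.4), this bounds the energy outside the discs.

On $\partial\Omega_j$ we now have $|m|\le C\mu$ and
$$A+\operatorname{Im}(\bar\phi D\phi)=\nabla\arg\phi-2m|\phi|^{-2}\operatorname{Im}(\bar\phi D\phi).$$
Stokes' theorem, the trace inequality and (3.9) yield $\int_{\Omega_j}\mathfrak n=\pi N_j+O(\mu^2)$, where $N_j$ is the winding number. By (2.4) this integral is at least $c$, because $x_j$ is a core. So $N_j\ge1$. Since $\mathfrak n\le\mathfrak e$, we also have $\sum N_j\le N$. Hence $N_j=1$.

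On $\Omega_j$, insert $\Psi=Y-\lambda(v_j)\Phi$ into (2.4). Up to errors of size $O(\mathfrak d)$ in $L^1$, we find $\mathfrak e=\Gamma(v_j)\mathfrak n$ and $\mathfrak p=\Gamma(v_j)v_j\mathfrak n$. This gives (ii). ∎

### 3.2. Iterative lemma

Put $w=(q,p)$. By (3.2), every solution satisfies
$$w_t=W(w,z),\qquad z_t=\mathcal A(w)z+G(w,z), \tag{3.10}$$
where, for $z=(z^0,z^1)$,
$$W=(p,-\mathcal D_q^*z^0),\qquad \mathcal Az=(z^1,-L_qz^0),\qquad G=(0,Q(p)-Q(z^0)).$$
We now treat $w\in(q_*+H^1)\times H^1$ and $z\in\mathcal Z=H^2\times H^1$ as independent variables. Let $\mathcal Z_-=H^1\times L^2$.

The error field of a graph $z=\zeta(w)$ is
$$\rho=\mathcal A\zeta+G(\cdot,\zeta)-\mathrm d\zeta\,W(\cdot,\zeta).$$
Starting from $\zeta_0=0$, we improve the graph by
$$\zeta_{k+1}=\zeta_k+\tilde\zeta_k,\qquad \tilde\zeta_k=-\mathcal A^{-1}\rho_k . \tag{3.11}$$
This is an explicit variant of the steps in [6, Appendix A] and [14]. It defines real analytic maps on the open set where $L_q:H^2\to L^2$ is invertible. We have $\zeta_1=(L^{-1}Q(p),0)$. Suppressing the argument $w$, we also have
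$$\rho_{k+1}=G(\zeta_{k+1})-G(\zeta_k)-\mathrm d\tilde\zeta_k\,W(\zeta_{k+1})-\mathrm d\zeta_k\big(W(\zeta_{k+1})-W(\zeta_k)\big). \tag{3.12}$$

To estimate these maps, fix a slow state $w_0$ and use its potential in all norms. For $w'=(q',p')$ put
$$|w'|=\|q'\|_1+\epsilon^{-1}\|p'\|_1 .$$
Regard all spaces as real and complexify them. For an analytic map $F$ on the complex ball $|w-w_0|<\nu$, define
$$[F]_\nu=\sup_{|w-w_0|<\nu}\Big(\|F(w)\|+\sup_\omega\ \sup_{|\omega w'|\le1}\|\omega\,\mathrm dF(w)w'\|\Big),$$
where $\omega$ runs over all weights. The target norm is that of $\mathcal Z$ for fast quantities and $|\cdot|$ for slow vector fields. The second term measures how locally $F$ depends on $w$.

**Lemma 3.5 (The Iterative Lemma).** *There are constants $\nu_0,K>0$ such that the following holds with $\nu_k=\nu_0/2-(k-1)K\epsilon$ for $k\ge1$. As long as $\nu_k>0$,*
$$[\zeta_1]_{\nu_0}\le C\epsilon^2,\qquad [\zeta_k-\zeta_1]_{\nu_k}\le C\epsilon^3,\qquad [\rho_k]_{\nu_k}\le C2^{-k}\epsilon^3 .$$

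*Proof.* The difference $(L_{q_0+g}-L_{q_0})f$ consists of terms of the types $g\nabla^Af$, $(\nabla^Ag)f$, $\phi_0gf$ and $g^2f$. By (2.1), these are bounded multilinear maps of $g\in H^1$ and $f\in H^2$ into $L^2$. Products are also bounded from $H^1\times H^2$ to $H^1$, and from $H^1\times H^1$ to $L^2$. In each of these estimates a weight may be placed on the product and on any one factor.

By (3.6) and a Neumann series, $\mathcal A^{-1}:\mathcal Z_-\to\mathcal Z$ is therefore uniformly bounded, in all weighted norms, on a ball of fixed radius $\nu_0\le1$. Using $\mathrm d(L^{-1})=-L^{-1}(\mathrm dL)L^{-1}$, we get $[\mathcal A^{-1}F]_\nu\le C[F]_\nu$. On the ball $\|p\|_1\le C\epsilon$, so $[\zeta_1]_{\nu_0}\le C_1\epsilon^2$.

If $[\zeta]_\nu,[\zeta']_\nu\le2C_1\epsilon^2$, the product estimates give
$$[W(\zeta)]_\nu\le C\epsilon,\qquad [W(\zeta)-W(\zeta')]_\nu\le C\epsilon^{-1}[\zeta-\zeta']_\nu,$$
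$$[G(\zeta)-G(\zeta')]_\nu\le C\epsilon^2[\zeta-\zeta']_\nu .$$

For a slow vector field $U$ and $0<h<\nu$, we have
$$[\mathrm dF\,U]_{\nu-h}\le Ch^{-1}[F]_\nu[U]_{\nu-h}. \tag{3.13}$$
To see this, apply Cauchy's estimate to $s\mapsto F(w+sU(w))$ and to $s\mapsto\omega\,\mathrm dF(w+sU(w))w'$ on the disc $|s|\le h/|U(w)|$. The remaining term in the derivative of $\mathrm dF\,U$ is $\mathrm dF\,\mathrm dU\,w'$. Its weighted norm is at most $[F]_\nu[U]_{\nu-h}|\omega w'|$.

Using (3.12) and (3.13) with $h=\nu_0/2$, we obtain $[\rho_1]_{\nu_1}\le C_2\epsilon^3$. Suppose that $[\rho_i]_{\nu_i}\le2^{1-i}C_2\epsilon^3$ for $1\le i\le k$. Then
$$[\zeta_i-\zeta_1]_{\nu_k}\le C\epsilon^3\le C_1\epsilon^2\qquad(1\le i\le k+1).$$
Taking $h=K\epsilon$ in (3.13), we conclude from (3.12) that
$$[\rho_{k+1}]_{\nu_{k+1}}\le C\Big(\epsilon^2+\frac{\epsilon}{K\epsilon}+\frac{\epsilon^2\epsilon^{-1}}{K\epsilon}\Big)[\rho_k]_{\nu_k}\le\frac12[\rho_k]_{\nu_k}$$
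if $K$ is large. This closes the induction. ∎

Set $\zeta=\zeta_n$ and $\rho=\rho_n$, with $n=\lfloor\nu_0/(2K\epsilon)\rfloor$. Neither $n$ nor (3.11) involves $w_0$. Hence, at every slow state and for every weight,
$$\|\zeta\|\le C\epsilon^2,\qquad \|\zeta-\zeta_1\|\le C\epsilon^3,\qquad \|\rho\|\le\mathrm e^{-c/\epsilon}, \tag{3.14}$$
$$\|\omega\,\mathrm d\zeta\,w'\|\le C\epsilon\|\omega w'\|_1,\qquad \|\mathrm d(\zeta-\zeta_1)w'\|\le C\epsilon^2\|w'\|_1 . \tag{3.15}$$

The construction commutes with translations and gauge transformations. Translate by $sv$, apply the gauge transformation with phase $-\int_0^sv\cdot A(x+s'v)\,\mathrm ds'$, and differentiate at $s=0$. For constant $v$ this gives
$$v\cdot\nabla^A\zeta(w)=\mathrm d\zeta(w)\big((v\cdot D\phi,\,vB),\ v\cdot\nabla^Ap\big). \tag{3.16}$$

The deviation from the slow manifold is
$$r=(r^0,r^1)=z-\zeta(w),\qquad R=\|r\| .$$
While the solution is slow, (3.10), (3.14) and (3.15) give
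$$r_t=\mathcal Ar+g,\qquad \|g\|\le C\epsilon R+\mathrm e^{-c/\epsilon}, \tag{3.17}$$
where $g=\rho+G(z)-G(\zeta)+\mathrm d\zeta\,(0,\mathcal D^*r^0)$.

### 3.3. The slow manifold and the defect

Let $Y=\Psi+\lambda\Phi$ with $\lambda=\lambda(v)$. The definitions give the pointwise identity
$$\xi:=(u+v\cdot D\phi,\ \alpha+vB)=\frac{\big(Y^p_1+\bar\lambda Y^b_1,\ Y^p_2+\lambda\overline{Y^b_2}\big)}{1+|\lambda|^2}. \tag{3.18}$$

**Lemma 3.6.** *Let $v$ be constant. At a slow state, for every weight,*
$$\big\|\omega\big((Y^b,\mathcal DY^p)-r\big)\big\|\le C\epsilon(\|\omega Y\|_2+R)+C\mathrm e^{-c/\epsilon}.$$

*Proof.* Let $X=\partial_t+v\cdot\nabla^A$ and $y=\|\omega Y\|_2$. We compute $Xr$ in two ways.

Put $\sigma=v\cdot A_t=\operatorname{Re}(\mathrm i\bar v\xi_2)$. Differentiating the definition of $\xi$ gives
$$Xp=\xi_t+(\mathrm i\sigma\phi,\,-\mathrm i\partial_+\sigma).$$
Since $Y_t=HY$, (3.18) implies that $\|\omega(Xp+\mathcal D^*Y^b)\|_1\le C\epsilon y$.

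Next, $b=Y^b-\lambda Jp$ and $[X,\mathcal D]=M(\xi)$. Therefore
$$Xb=\mathcal DY^p+v\cdot\nabla^AY^b-\lambda JXp,\qquad Xb_t=\mathcal DXp+M(\xi)p .$$
Together with (3.1) and (3.3), this shows that
$$\big\|\omega\big(Xz-\mathcal A(Y^b,\mathcal DY^p)\big)\big\|_{\mathcal Z_-}\le C\epsilon y .$$
By (3.16) we have $X\zeta(w)=\mathrm d\zeta\,(\xi,Xp)$. So $\|\omega X\zeta(w)\|\le C\epsilon y$ by (3.15).

On the other hand, (3.17) gives
$$\|Xr-\mathcal Ar\|_{\mathcal Z_-}\le C\epsilon R+\mathrm e^{-c/\epsilon}.$$
Compare the two expressions for $Xr=Xz-X\zeta$, and invert $\mathcal A$ by means of (3.6). ∎

**Corollary 3.7.** *Consider a slow state with separated cores. For any velocities,*
$$R\le C(\mathfrak d+\mathrm e^{-cd}+\mathrm e^{-c/\epsilon}). \tag{3.19}$$
*For the fitted velocities,*
$$\mathfrak d\le C(R+\mathrm e^{-cd}+\mathrm e^{-c/\epsilon}). \tag{3.20}$$

*Proof.* Let $Y$ be as in (2.6). Put $Y_{(j)}=\Psi+\lambda(v_j)\Phi$ for $j\ge1$, and $Y_{(0)}=\Psi$.

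For $j\ge1$, the difference $Y_{(j)}-Y$ vanishes on $\Omega_j$, and $\omega_j=\omega_0$ outside $\Omega_j$. Thus (3.9) gives
$$\|\omega_jY_{(j)}\|_2\le C(\mathfrak d+\mathrm e^{-cd}).$$
Since $\max_{j\ge1}\omega_j=1$ everywhere, we have $R\le C\sum_{j\ge1}\|\omega_jr\|$. Lemma 3.6 now gives (3.19), after the term $C\epsilon R$ has been absorbed.

For the fitted velocities, the product $(\omega_jY_{(j)}^p,n_k)$ vanishes if $k=j$ and is $O(\mathrm e^{-cd})$ otherwise. By (3.7) and Lemma 3.6,
$$\|\omega_jY_{(j)}\|_2\le C\big(R+\epsilon\|\omega_jY_{(j)}\|_2+\mathrm e^{-cd}+\mathrm e^{-c/\epsilon}\big),\qquad 0\le j\le N .$$
The second term on the right can be absorbed. Let $\chi_j$ be the cutoffs in (2.6), and put $\chi_0=1-\sum_{j\ge1}\chi_j$. Then $Y=\sum_{j=0}^N\chi_j\omega_jY_{(j)}$, and (3.20) follows. ∎

### 3.4. Free flight

**Lemma 3.8.** *Let $x_j(t)$ be straight lines with velocities $v_j$. Assume that their mutual distances are at least $d(t)=\theta\epsilon|t|$ on the intervals below, and let $\mathfrak d(t)$ be the corresponding defect. Suppose that at time $t_0$ the state is slow, $|\phi(x_j)|\le\frac12$ and $\mathfrak d\le\mathrm e^{-\theta d}$.*

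*(a) If $t_0\le-\epsilon^{-2}$, then $\mathfrak d(t)\le\mathrm e^{-c\epsilon|t|}$ for $t_0\le t\le-\epsilon^{-3/2}$.*

*(b) If $t_0\ge\theta\epsilon^{-2}$, then $\mathfrak d(t)\le\mathrm e^{-c/\epsilon}$ for $t_0\le t\le\mathrm e^{c/\epsilon}$.*

*On these intervals the state remains slow, $|\phi(t,x_j(t))|\le\frac34$, and $\mathfrak d(t)\le|t|^{-2}$.*

*Proof.* We work on the maximal subinterval, starting at $t_0$, on which the state is slow and $|\phi(t,x_j(t))|\le\frac34$. By (3.2),
$$Y_t=HY+\Sigma\Phi,\qquad \Sigma=\lambda_t-[H,\lambda].$$
The matrix $\Sigma$ is supported where $\omega_0=1$. It is $O(1/|t|)$, as are its first two spatial derivatives. So (3.9) gives
$$\|\Sigma\Phi\|_k\le C|t|^{-1}(\|Y\|_k+\mathrm e^{-cd}).$$

Let $h_k=\|H^kY\|_0$ for $k=0,1,2$. By (3.4), $\|Y\|_k$ is equivalent to $h_0+\dots+h_k$. The operator $H$ is skew-adjoint, and $H_t$ is multiplication by components of $p$. Hence
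$$\dot h_k\le C|t|^{-1}(h_k+\mathrm e^{-cd})+C\sum_{i<k}h_i .$$
The function $h=h_0+|t|^{-1}h_1+|t|^{-2}h_2$ therefore satisfies
$$\dot h\le C|t|^{-1}(h+\mathrm e^{-cd}).$$
In case (a), Gronwall's inequality gives
$$\mathfrak d(t)\le|t_0|^C\mathfrak d(t_0)+\int_{|t|}^\infty s^C\mathrm e^{-c\epsilon s}\,\mathrm ds .$$
In case (b), it gives
$$\mathfrak d(t)\le t^C\big(\mathfrak d(t_0)+\mathrm e^{-cd(t_0)}\big).$$
In case (a) the powers are absorbed by the exponentials, because $\epsilon s\ge s^{1/3}$ for $s\ge\epsilon^{-3/2}$. In case (b) they are absorbed if $c$ is small. This proves all the stated bounds on $\mathfrak d$ on the maximal subinterval.

By (3.18), the rate of change of $|\phi(t,x_j(t))|$ is at most $C\mathfrak d\le C|t|^{-2}$. So this quantity stays below $\frac12+C\epsilon^{3/2}$. Also, from $b=Y^b-\lambda Jp$ and $b_t=\mathcal D(Y^p-\lambda\tau)$, we get
$$\|z\|\le C(\mathfrak d+\epsilon^2+|t|^{-1})\le C\epsilon^{3/2}. \tag{3.21}$$
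Both conditions defining the subinterval are strictly improved, so it is the whole interval. ∎

### 3.5. Stability of the slow manifold

Part (a) of the next lemma is the argument of [6, Corollary 2.2]. Part (b) is the improvement needed before the collision.

**Lemma 3.9.** *(a) If the solution is slow on $[s,t]$, then*
$$R(t)\le C\mathrm e^{C\epsilon(t-s)}\big(R(s)+\mathrm e^{-c/\epsilon}\big).$$

*(b) In the situation of Lemma 3.8(a), if $-\epsilon^{-2}\le s\le t\le-\epsilon^{-3/2}$, then*
$$R(t)\le\epsilon^{-C}\big(R(s)+\mathrm e^{-c/\epsilon}\big).$$

*Proof.* The function $r$ is $C^1$ in time with values in $\mathcal Z$. By (3.17), $\mathcal Ar\in\mathcal Z$, so $r\in H^3\times H^2$. This justifies the calculations below.

By (3.5), the Lyapunov function
$$\ell=\|Lr^0\|_0^2+\langle Lr^1,r^1\rangle$$
is equivalent to $R^2$. The terms coming from $\mathcal Ar$ cancel in its derivative, which leaves
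$$\dot\ell=2\langle Lr^0,L_tr^0\rangle+\langle L_tr^1,r^1\rangle+2\langle Lr^0,Lg^0\rangle+2\langle Lr^1,g^1\rangle . \tag{3.22}$$
The operator $L_t$ has norm $O(\epsilon)$ from $H^2$ to $L^2$ and from $H^1$ to $H^{-1}$. Hence $\dot\ell\le C\epsilon\ell+C\mathrm e^{-c/\epsilon}\sqrt\ell$, and (a) follows.

For (b), let $\lambda(t,x)$ be given by (2.6) and $v(t,x)$ by (2.2). On the present interval, $\epsilon^2$, $\mathfrak d$ and the derivatives of $\lambda$ are all $O(1/|t|)$. So is $\|z\|$, by (3.21). From (3.14) and (3.15) we get, in $\mathcal Z$,
$$g=\big(L^{-1}\mathrm dQ(p)\mathcal D^*r^0,\,0\big)+O\big(R/|t|+\mathrm e^{-c/\epsilon}\big). \tag{3.23}$$

Introduce the real linear operators
$$\Lambda f=\big(2\lambda f_1,\,2\operatorname{Re}(\lambda\bar f_2)\big),\qquad S=\Lambda\mathcal D^*,\qquad V=v\cdot\nabla^A,$$
and the corrected Lyapunov function
$$\tilde\ell=\ell+2\langle Lr^0,(S-2V)r^1\rangle-2\langle Lr^1,(S-V)r^0\rangle .$$
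Then $\tilde\ell=\ell+O(\epsilon R^2)$. When the correction is differentiated, the terms containing $g$, $L_t$, $S_t$ or $V_t$ are $O(R^2/|t|+\mathrm e^{-c/\epsilon}R)$. Up to an error of this size, (3.22) and (3.23) give
$$\begin{aligned}\dot{\tilde\ell}={}&2\big\langle Lr^0,(L_t+[V,L])r^0\big\rangle+\big(\langle L_tr^1,r^1\rangle-2\langle Lr^1,Vr^1\rangle\big)\\&+2\langle Lr^0,VLr^0\rangle+2\big\langle Lr^0,(\mathrm dQ(p)\mathcal D^*+[L,S])r^0\big\rangle .\end{aligned}$$
We show that each of these four terms is $O(R^2/|t|)$.

*First term.* Let $X=\partial_t+V$. The commutator $[X,\nabla^A_k]$ is $-(\partial_kv)\cdot\nabla^A$ plus multiplication by a component of $\xi_2$. Moreover $X|\phi|^2=2\operatorname{Re}(\bar\phi\xi_1)$. By (3.18), $\|\xi\|_2\le C\mathfrak d$. Hence $[X,L]=L_t+[V,L]$ has norm $O(1/|t|)$, both from $H^2$ to $L^2$ and from $H^1$ to $H^{-1}$.

*Second and third terms.* After integration by parts, the second term equals
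$$\langle[X,L]r^1,r^1\rangle+\langle Lr^1,(\operatorname{div}v)r^1\rangle,$$
and the third equals $-\langle Lr^0,(\operatorname{div}v)Lr^0\rangle$. Both have the required size.

*Fourth term.* By (3.1),
$$L\mathcal D^*-\mathcal D^*L=M(\tau)\mathcal D^*+\mathcal D^*M(b).$$
The definitions give $\Lambda M(\tau)=\mathrm dQ(\lambda\tau)$. Since $p+\lambda\tau=Y^p$, it follows that
$$\mathrm dQ(p)\mathcal D^*+[L,S]=\mathrm dQ(Y^p)\mathcal D^*+[L,\Lambda]\mathcal D^*+\Lambda\mathcal D^*M(b).$$
The right-hand side has norm $O(1/|t|)$ from $H^2$ to $L^2$.

Thus $\dot{\tilde\ell}\le C\tilde\ell/|t|+C\mathrm e^{-c/\epsilon}\sqrt{\tilde\ell}$. Integration proves (b). ∎

### 3.6. Proof of Theorem 2.1

By (H1), the incoming lines are at mutual distances at least $\theta\epsilon|t|$ for $t\le-\epsilon^{-3/2}$. By (H2), Lemma 3.8(a) applies. At $t=-\epsilon^{-2}$ it gives $\mathfrak d\le\mathrm e^{-c/\epsilon}$, with $d=\theta/\epsilon$.

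At that time, (3.19) gives $R\le\mathrm e^{-c/\epsilon}$, and Lemma 3.4 gives
$$E=\pi\sum_j\Gamma(v_j^-)+O(\mathrm e^{-c/\epsilon}),\qquad P=\pi\sum_j\Gamma(v_j^-)v_j^-+O(\mathrm e^{-c/\epsilon}). \tag{3.24}$$
By Lemma 3.9(b), the bound on $R$ persists, with a smaller $c$, up to $t=-\epsilon^{-3/2}$.

From then on, as long as the solution is slow and $t\le\delta\epsilon^{-2}$, Lemma 3.9(a) yields
$$R(t)\le C\exp\big(C\delta/\epsilon+C\epsilon^{-1/2}-c/\epsilon\big).$$
Choose $\delta$ so that $C\delta\le c/2$. Then $\|z\|\le R+\|\zeta\|\le C\epsilon^2<\epsilon$, so the solution remains slow. We have shown that
$$R(t)\le\mathrm e^{-c/\epsilon}\qquad\text{for }-\epsilon^{-2}\le t\le T. \tag{3.25}$$

The zeros $x_j$ are separated cores if $d_0$ is large. Take their fitted velocities. Statement (i) follows from (3.20) and (3.25), and (ii) follows from Lemma 3.4. Summing (ii) over $j$ and comparing with (3.24) proves (iii). ∎

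### 3.7. Remarks on the proof of Theorem 2.1

**Remark 3.10.** The operator $L$ has continuous spectrum, and its eigenvalues below the continuum depend on the positions of the vortices. As in [6], resonances between these frequencies play no role. We used only the positivity (3.5) of $L$.

**Remark 3.11.** We do not prove a lower bound for the radiation or identify the best exponent $c$. Theorem 2.2 stops at $t=\mathrm e^{c/\epsilon}$, when the vortices are exponentially far apart, and makes no claim about the limit $t\to+\infty$. For $N\ge3$ we do not prove that all the vortices separate. When they do, along diverging lines, Lemma 3.8(b) again extends the estimate to exponentially long times.

## 4. The scattering of two vortices

In this section we prove Theorem 2.2. We first show that the virial increases on the slow manifold, and then deduce that the vortices separate. A quantity is called *negligible* if it is $O(\epsilon^k)$ for every $k$. By (3.24), the total momentum $P$ is negligible.

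Let $T'=\epsilon^{-3/2}$. By Lemmas 3.8 and 3.4, at time $-T'$ the energy outside a disc of radius $C\epsilon^{-1/2}$ about the origin is negligible. We have $\mathfrak e_t+\operatorname{div}\mathfrak p=0$ and $|\mathfrak p|\le\mathfrak e$. Hence the energy in $|x|\ge2T$ is negligible for all $-T'\le t\le T$.

Define the virial
$$I(t)=\int\chi\big(x/(3T)\big)\,x\cdot\mathfrak p\,\mathrm dx .$$
By (2.4) we have $\int|\mathfrak p|\le C\epsilon$, and so $|I(-T')|\le C\epsilon^{1/2}$.

**Lemma 4.1.** *We have $\dot I\ge c\epsilon^2$ on $[-T',T]$. In particular, $I(T)\ge c>0$.*

*Proof.* The stress tensor of (2.3) is bounded by $C\mathfrak e$, and its trace is $|u|^2+B^2-m^2$. Conservation of momentum therefore gives, up to a negligible error,
$$\dot I=\|u\|_0^2+\langle\beta,\gamma\rangle .$$

Let $L_2=-\Delta+|\phi|^2$. By (3.14) and (3.25), $\|z\|\le C\epsilon^2$ and
$$\beta=L_2^{-1}|u|^2+O(\epsilon^3)\quad\text{in }L^2 .$$
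By (3.1), $L\tau=Q(\tau)-\mathcal D^*J\mathcal D^*b$, so
$$\gamma=L_2^{-1}|\eta|^2+O(\epsilon^2)\quad\text{in }L^2 .$$
The maximum principle shows that $L_2^{-1}$ preserves positivity. Hence $\langle\beta,\gamma\rangle\ge-C\epsilon^3$.

It remains to show that $\|u\|_0\ge c\epsilon$. At time $-T'$ we have $\|\Psi\|_0\ge\|\lambda\Phi\|_0-\mathfrak d\ge c\epsilon$, because $|v_1^-|\ge\theta\epsilon$. This norm is conserved, and $\|b\|_0\le C\epsilon^2$. So $\|p\|_0\ge c\epsilon$.

The two components of $\mathcal Dp=b_t=O(\epsilon^2)$ give
$$\|\nabla\alpha\|_0\le C\|u\|_0+C\epsilon^2,\qquad \|\phi\alpha\|_0^2=\langle u,D_-(\phi\alpha)\rangle+O(\epsilon^3)\le C\epsilon\|u\|_0+C\epsilon^3 .$$
By (3.5), it follows that $\|p\|_0^2\le C\epsilon\|u\|_0+C\epsilon^3$. Thus $\|u\|_0\ge c\epsilon$. ∎

**Lemma 4.2.** *The field $\phi(T)$ has two zeros at distance at least $c/\epsilon$.*

*Proof.* We work at time $T$. The core set $Z$ is non-empty, since $\phi$ has a zero. It lies in $|x|\le2T+1$, since the unit disc about a core carries energy at least $c$.

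Exponentiating a smoothed and truncated distance function gives a weight that is negligible on $Z$ and equals $1$ at distance at least $\epsilon^{-1/4}$ from $Z$. Apply the second estimate in (3.6) with this weight to $p$ and to $\tau$. The fields $\mathcal Dp$, $\mathcal D\tau$ and $b$ are $O(\epsilon^2)$ in $L^2$. So the energy at distance at least $\epsilon^{-1/4}$ from $Z$ is $O(\epsilon^4)$.

Choose $x_0\in Z$. Since $x_0\cdot P$ is negligible, Lemma 4.1 gives
$$c\le I(T)-x_0\cdot P\le C\epsilon\big(\operatorname{diam}Z+\epsilon^{-1/4}\big)+CT\epsilon^4 .$$
Hence there are two cores at a distance $d\ge c/\epsilon$. By (3.20), (3.25) and Lemma 3.4, $\phi$ has winding number one around each of the corresponding discs $\Omega_j$. So each of these discs contains a zero. ∎

*Proof of Theorem 2.2.* Let $x_1,x_2$ be the zeros from Lemma 4.2, and let $v_1^+,v_2^+$ be their fitted velocities. Apply Theorem 2.1(iii) with $d=c/\epsilon$. The momentum relation gives $v_1^++v_2^+=O(\mathrm e^{-c/\epsilon})$. The energy relation then gives $|v_1^+|^2-|v_1^-|^2=O(\mathrm e^{-c/\epsilon})$. This proves the estimate for the velocities.

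Next apply Theorem 2.1(ii) with $d=\epsilon^{-1/4}$, which leaves the fitted velocities unchanged. We obtain
$$I(T)=\pi\sum_j\Gamma(v_j^+)\,x_j\cdot v_j^++O(\epsilon^{3/4})=\frac\pi2\Gamma(v_1^+)\,(x_1-x_2)\cdot(v_1^+-v_2^+)+O(\epsilon^{3/4}).$$
By Lemma 4.1, the last scalar product is positive. The lines $x_j^+(t)=x_j+v_j^+(t-T)$ therefore satisfy
$$|x_1^+(t)-x_2^+(t)|^2\ge|x_1-x_2|^2+|v_1^+-v_2^+|^2(t-T)^2\ge(c\epsilon t)^2\qquad(t\ge T).$$

If $\theta'>0$ is small enough, Theorem 2.1(i) with $d=\theta'\epsilon T$ gives $\mathfrak d(T)\le\mathrm e^{-\theta'd}$. So Lemma 3.8(b) applies, with $\theta'$ in place of $\theta$ and with $t_0=T$. This proves (i) for $T\le t\le\mathrm e^{c/\epsilon}$. Statements (ii) and (iii) follow from Lemma 3.4 and (3.24). ∎
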